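\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Liouville theorems for cooperative variational systems]
{Liouville theorems and universal estimates\\ for cooperative variational systems\\ under the Pohozaev condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Liouville theorem, in every dimension, for cooperative elliptic systems with nonnegative nonlinearities and a possibly indefinite variational structure. The only growth assumption is the strict Pohozaev inequality. The number of equations is arbitrary, the nonlinearity need not be homogeneous or of separated form, and the solutions need not be bounded. The Lane-Emden conjecture is a special case, and its extension to general coupled Hamiltonians follows. For scale invariant systems our condition is necessary and sufficient.

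We also treat half-spaces and systems of inequalities. For Hamiltonian systems we obtain a universal Harnack inequality, and singularity and decay estimates, without regular variation.

The main tool is a local Pohozaev inequality for supersolutions. It is proved by minimizing each component over a segment and treating the half-length of the segment as a new space variable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
We consider elliptic systems
\begin{equation}\label{sys}
-\Delta U=f(U),\qquad U=(u_1,\dots,u_m):\Omega\subset\Rn\to K:=[0,\infty)^m,
\end{equation}
where $n\ge3$ and $m\ge1$. Inequalities between vectors are understood componentwise. Solutions, as well as supersolutions ($-\Delta U\ge f(U)$), are always nonnegative and belong to $W^{2,r}_{loc}$ for every finite $r$. If a boundary condition is prescribed, they are continuous up to the boundary.

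For the two model problems, the Liouville property is decided by the sign in the Pohozaev identity. The scalar result is due to Gidas and Spruck \cite{GS}.

\medskip
\noindent{\bf Theorem A.} {\it If $1<p<\frac{n+2}{n-2}$, then $u\equiv0$ is the only solution of $-\Delta u=u^p$ in $\Rn$.}
\medskip

The corresponding statement for systems was known as the Lane-Emden conjecture. It was proved for $n=3$ in \cite{SZ96,PQS}, for $n=4$ in \cite{So}, and recently in all dimensions in \cite{OA}. Another proof is given in \cite{Mi26}.

\medskip
\noindent{\bf Theorem B.} {\it If $p,q>0$ and
\begin{equation}\label{hyp}
\frac1{p+1}+\frac1{q+1}>\frac{n-2}n,
\end{equation}
then the system $-\Delta u=v^p$, $-\Delta v=u^q$ has only the zero solution in $\Rn$.}
\medskip

Quittner and Souplet \cite{QS} investigated Liouville theorems, and the universal estimates that they imply, for systems which are not scale invariant. For gradient systems $-D\Delta U=\nabla F(U)$, with $D$ a positive diagonal matrix, they obtained the following result \cite[Theorem 2.1]{QS}.

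\medskip
\noindent{\bf Theorem C.} {\it Suppose that, on bounded subsets of $K$ and for some $\xi\in(0,\infty)^m$,
$$|\nabla F|\le C|U|^q,\qquad \xi\cdot\nabla F\ge c|U|^p,\qquad 2nF-(n-2)U\cdot\nabla F\ge c|U|^{p+1},$$
where $q\le p$ are both sufficiently close to some $p_0>1$. If $p_0<\frac{n+2}{n-2}$ and $(n-3)p_0<n-1$, then every bounded solution in $\Rn$ is zero. The same holds for the Dirichlet problem in a half-space if $p_0<\frac n{n-2}$.}
\medskip

A Pohozaev identity is available for every variational system \cite{PS,vdV,Mi93}. It is therefore natural to ask whether its sign alone implies the Liouville property, with no reference to powers, to the form of the coupling, or to the dimension. We show that it does for cooperative systems, provided the inequality is strict. We also derive universal estimates directly from it, without rescaling limits.

\subsection{Earlier methods and results}
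The following methods are the closest to our problem.

\begin{itemize}
\item[(a)] Moving planes and moving spheres \cite{dFF,RZ}. They apply to cooperative systems, variational or not, but they require each equation to be subcritical by itself. They do not reach the hyperbola in \eqref{hyp} away from the diagonal.

\item[(b)] Pohozaev identities combined with estimates on spheres \cite{SZ96,So,QS12,QS}. Cooperativity is not needed, but the whole subcritical range is obtained only for $n\le4$. See \cite{BY} concerning the sharpness of the resulting exponent for competitive systems.

\item[(c)] Comparison of intervals in the superlevel sets of the sources, within the integral formulation \cite{OA}. This method has been adapted to fractional orders \cite{MW} and to the critical Lane-Emden system \cite{GHPY}. It has also been applied to the systems
\begin{equation}\label{LE}
-\Delta u=f_1(v),\qquad -\Delta v=f_2(u)
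\end{equation}
with monotone $f_i$, under a Pohozaev condition together with lower bounds on $sf_i'/f_i$ \cite[Theorem 1.1]{HLZ} or lower power bounds on $f_i$ \cite[Theorem 7.1]{Mi26}. In these works each source is a monotone function of a single unknown, so that the two have the same level sets.
\end{itemize}

With (c) we share the general plan, which is to prove a universal local energy bound and then let the radius tend to infinity. We also share the use of one-dimensional sections and the separation of short and long range interactions. The inequality at the core of our proof is different. It does not involve level sets or an integral form of the system. It comes from the Hamiltonian identity on hyperplanes (see \cite{Gui}), which becomes an inequality for monotone supersolutions. Theorems A--C are not used.

\subsection{Outline}
Section \ref{SL} contains the Liouville theorems. Their optimality and some examples are discussed in Section \ref{SE}, and the universal estimates are stated in Section \ref{SU}. In Section \ref{SP} we establish the Pohozaev inequality for supersolutions and deduce the main theorem. The other results are proved in Sections \ref{SPU} and \ref{SPR}. A covering lemma is recalled in the appendix.

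\section{Liouville type theorems}\label{SL}

\subsection{The whole space}
We assume that the system is cooperative, with nonnegative nonlinearities:
\begin{equation}\label{coop}
f\in C(K;K),\qquad f_i \text{ is nondecreasing in } u_j \text{ for all } j\ne i.
\end{equation}
We also assume that it is variational: there are a symmetric matrix $A=(a_{ij})$ with entries $a_{ij}\ge0$ and a function $H\in C^1(K)$ such that
\begin{equation}\label{var}
Af=\nabla H,\qquad H(0)=0.
\end{equation}
The matrix $A$ need not be positive definite. We write
$$\la U,V\ra=\sum_{i,j}a_{ij}u_iv_j,\qquad \la\nabla U,\nabla V\ra=\sum_{i,j}a_{ij}\nabla u_i\cdot\nabla v_j,$$
so that the Lagrangian is $\frac12\la\nabla U,\nabla U\ra-H(U)$. Given weights
\begin{equation}\label{weights}
b_1,\dots,b_m>0,\qquad b_i+b_j=n-2\ \text{ whenever } a_{ij}\neq0,
\end{equation}
we set $bU=(b_1u_1,\dots,b_mu_m)$ and define the Pohozaev function
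$$P(U)=nH(U)-bU\cdot\nabla H(U).$$
Our subcriticality condition is that, for some $\delta>0$,
\begin{equation}\label{poh}
P(U)\ge\delta H(U),\qquad U\in K.
\end{equation}
Finally, we use the nondegeneracy condition
\begin{equation}\label{nondeg}
H(U)>0\ \text{ and }\ f(U)\neq0,\qquad U\in K\setminus\{0\}.
\end{equation}
Its second part is necessary, since zeros of $f$ are constant solutions.

\begin{theorem}\label{main}
Assume \eqref{coop}--\eqref{nondeg}. If $U$ is a solution of \eqref{sys} in $\Rn$, then $U\equiv0$. The same conclusion holds if $U$ only satisfies, in $\Rn$,
\begin{equation}\label{ineq}
-\Delta U\ge f(U),\qquad -\la bU,\Delta U\ra\le(n-\delta)H(U).
\end{equation}
\end{theorem}

For gradient systems one takes $A=D$, $H=F$ and $b_i=(n-2)/2$. Then $2P$ is the expression which appears in Theorem C.

The case of main interest is $m=2$, $A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which gives the Hamiltonian system
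\begin{equation}\label{ham}
-\Delta u=H_v(u,v),\qquad -\Delta v=H_u(u,v).
\end{equation}
For this system we assume that
\begin{equation}\label{hamH}
\begin{gathered}
H\in C^1(K),\quad H(0)=0,\quad H>0\text{ on }K\setminus\{0\},\\
H\text{ is nondecreasing and convex in each variable separately,}
\end{gathered}
\end{equation}
and that, for some $p,q>0$ satisfying \eqref{hyp},
\begin{equation}\label{hamP}
\frac{uH_u}{q+1}+\frac{vH_v}{p+1}\le H\quad\text{on }K.
\end{equation}
The second line of \eqref{hamH} is exactly \eqref{coop}. No sign is imposed on the mixed derivative of $H$, which need not exist. Condition \eqref{hamP} gives \eqref{poh} with
\begin{equation}\label{sigma}
b_1=\frac\sigma{q+1},\quad b_2=\frac\sigma{p+1},\quad\delta=n-\sigma,\qquad \sigma=(n-2)\Bigl(\frac1{p+1}+\frac1{q+1}\Bigr)^{-1}.
\end{equation}

\begin{corollary}\label{corham}
Assume \eqref{hamH}, \eqref{hamP}, and $\nabla H\ne0$ on $K\setminus\{0\}$. Then \eqref{ham} has no nontrivial solution in $\Rn$.
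\end{corollary}

For bounded solutions, strictness is needed only near the origin. This allows terms of critical growth.

\begin{theorem}\label{bounded}
Assume \eqref{coop}--\eqref{weights} and \eqref{nondeg}. Suppose that $P\ge0$ on $K$ and that, for some $\delta>0$, $P\ge\delta H$ in a neighborhood of $0$. If $U$ is a bounded solution of \eqref{sys} in $\Rn$, then $U\equiv0$.
\end{theorem}

\subsection{The half-space}
In domains with boundary we add the lower bound
\begin{equation}\label{theta}
U\cdot\nabla H(U)\ge\theta H(U),\qquad U\in K,\quad\text{for some }\theta>0.
\end{equation}
It holds with $\theta=1$ whenever $f$ is nondecreasing in all its variables.

\begin{theorem}\label{half}
Assume \eqref{coop}--\eqref{nondeg} and \eqref{theta}. If $U$ is a solution of \eqref{sys} in $\Rn_+=\{x_n>0\}$ with $U=0$ on $\partial\Rn_+$, then $U\equiv0$.
\end{theorem}

Again $U$ may be unbounded and $f$ is merely continuous.

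\section{Optimality and examples}\label{SE}

\subsection{Scale invariant systems}
Suppose that there are $\alpha_1,\dots,\alpha_m,\gamma>0$ such that, for all $\lambda>0$ and $U\in K$,
\begin{equation}\label{homog}
\begin{gathered}
f_i(\lambda^{\alpha_1}u_1,\dots,\lambda^{\alpha_m}u_m)=\lambda^{\alpha_i+2}f_i(U),\\
\alpha_i+\alpha_j=\gamma\ \text{ whenever }a_{ij}\ne0.
\end{gathered}
\end{equation}
In this class the Liouville problem is completely solved.

\begin{theorem}\label{sharp}
Assume \eqref{coop}, \eqref{var}, \eqref{homog}, and $H>0$ on $K\setminus\{0\}$. Then \eqref{sys} has a nontrivial solution in $\Rn$ if and only if $\gamma\le n-2$. In that case it has a bounded radial one.
\end{theorem}

The existence part follows a classical pattern; compare \cite{SZ98} for Hamiltonian systems. The new part is nonexistence.

\subsection{Examples}
Let $p,q>0$ satisfy \eqref{hyp}.

\begin{example}\label{ex1}
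Corollary \ref{corham} and Theorem \ref{half} apply to
$$H=u^{q+1}+v^{p+1}+\lambda u^{k}v^{l},\qquad\lambda\ge0,\quad k,l\ge1,\quad\frac k{q+1}+\frac l{p+1}\le1,$$
and to
$$H=\bigl(u^{k(q+1)}+v^{k(p+1)}\bigr)^{1/k},\qquad k>1.$$
In the second case $H_{uv}<0$, so that each source decreases in one of the unknowns. They also apply to any finite sum of such functions, formed with the same or with smaller values of $p$ and $q$.
\end{example}

\begin{example}\label{ex2}
Let $f_1,f_2$ be continuous and nondecreasing on $[0,\infty)$ and positive on $(0,\infty)$. Suppose that
\begin{equation}\label{LEP}
sf_1(s)\le(p+1)\int_0^sf_1,\qquad sf_2(s)\le(q+1)\int_0^sf_2,\qquad s>0.
\end{equation}
Then \eqref{LE} has no nontrivial solution in $\Rn$, nor in $\Rn_+$ with zero boundary values. In $\Rn$, and under the additional lower bounds mentioned in (c), this is contained in \cite{HLZ,Mi26}.
\end{example}

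\begin{example}
By \eqref{sigma} and the second part of Theorem \ref{main}, the inequalities
$$v^p\le-\Delta u\le\Lambda v^p,\qquad u^q\le-\Delta v\le\Lambda u^q$$
have no nontrivial solution in $\Rn$ if
$$\frac1{p+1}+\frac1{q+1}>\Lambda\,\frac{n-2}n .$$
Within these bounds the sources may depend in any way on $x$, on $u,v$ and on their derivatives. The system actually satisfied by $(u,v)$ need be neither variational nor cooperative.
\end{example}

\begin{remark}
We do not treat the borderline case $\delta=0$, which is settled in \cite{GHPY} for the pure Lane-Emden system, nor the weights and nonlocal operators of \cite{OA,MW,HLZ}. Theorem C allows sign-changing, competitive nonlinearities, and is therefore not contained in our results.
\end{remark}

\section{Universal bounds}\label{SU}

For a given $U$, we denote by $M(x,r)\in K$ the vector with components $\min_{\overline B_r(x)}u_i$, and we set
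$$\Gamma(U)=\sum_{i,j}a_{ij}|\nabla u_i|\,|\nabla u_j|.$$
The first estimate bounds the energy in a ball in terms of the minimum of the solution there.

\begin{theorem}\label{energy}
Assume \eqref{coop}--\eqref{poh} and \eqref{theta}. There exists $C=C(n,m,b,\delta,\theta)$ such that every solution of \eqref{sys}, or of \eqref{ineq}, in $B_{40R}(x)$ satisfies
$$\int_{B_R(x)}\bigl(\Gamma(U)+H(U)\bigr)\le CR^{n-2}\la M(x,R),M(x,R)\ra.$$
\end{theorem}

For Hamiltonian systems whose coupling terms are dominated by the uncoupled ones, this leads to pointwise estimates.

\begin{theorem}\label{harnack}
Assume \eqref{hamH}, \eqref{hamP} and, for some $L\ge1$,
\begin{equation}\label{dom}
H\le L(uH_u+vH_v),\qquad H(u,v)\le L\bigl(H(u,0)+H(0,v)\bigr)\quad\text{on }K.
\end{equation}
There exists $C=C(n,p,q,L)$ with the following property. If $(u,v)$ is a solution of \eqref{ham} in a domain $\Omega\ne\Rn$, $x\in\Omega$ and $d={\rm dist}(x,\partial\Omega)$, then
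\begin{equation}\label{harn}
\sup_{B_{d/2}(x)}u\le C\inf_{B_{d/2}(x)}u,\qquad\sup_{B_{d/2}(x)}v\le C\inf_{B_{d/2}(x)}v,
\end{equation}
\begin{equation}\label{point}
H(u(x),v(x))\le C\,\frac{u(x)v(x)}{d^2}.
\end{equation}
\end{theorem}

Harnack inequalities of this kind for subcritical scalar equations go back to \cite{SZ02}.

\begin{example}
In Example \ref{ex2}, condition \eqref{dom} holds with $L=1$. Hence every solution of \eqref{LE}, in any domain, satisfies
$$uf_2(u)+vf_1(v)\le C(n,p,q)\,uv\,d^{-2}.$$
Put $h_i(s)=sf_i(s)$ and $t=h_1(v)+h_2(u)$. Wherever $t>0$, it follows that
$$\frac t{h_1^{-1}(t)\,h_2^{-1}(t)}\le C(n,p,q)\,d^{-2}.$$
This is the quantity behind the singularity and decay estimates in \cite[Theorems 4.1 and 4.2]{QS}, which assume regular variation. The interior bounds in \cite{HLZ} assume two-sided bounds on $sf_i'/f_i$ instead. Here neither is needed, and the constant is the same for all nondecreasing $f_1,f_2$ satisfying \eqref{LEP}.
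\end{example}

\section{Proof of Theorem \ref{main}}\label{SP}

\subsection{A Pohozaev inequality for supersolutions}
Write $B_r=B_r(0)$. Fix $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\eta=1$ on $B_{1/2}$. Theorem \ref{main} will follow from the next result.

\begin{theorem}\label{key}
Assume \eqref{coop}--\eqref{weights} and $P\ge0$ on $K$. For every $\eps>0$ there exists $C_\eps=C(n,m,b,\eps)$ such that every supersolution $U$ in $B_5$ satisfies, with $M=M(0,1)$,
\begin{equation}\label{keyineq}
\begin{aligned}
\int\eta\bigl(nH(U)+\la bU,\Delta U\ra\bigr)
&\le\eps\int_{B_2}\bigl(H(U)-\la U,\Delta U\ra\bigr)\\
&\qquad+C_\eps\bigl(\la M,M\ra+H(M)\bigr).
\end{aligned}
\end{equation}
\end{theorem}

For a solution, the left-hand side equals $\int\eta P(U)$. The Pohozaev identity with a cutoff bounds it by a fixed multiple of the energy in a larger ball. The point of \eqref{keyineq} is that this multiple can be made arbitrarily small.

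The idea is as follows. Starting from a hyperplane, we replace each component of $U$ by its minimum over the normal segment of half-length $s$. By cooperativity this gives a supersolution in which $s$ plays the role of the normal variable. It is nonincreasing in $s$, so the Hamiltonian identity survives as an inequality, even though $A$ is indefinite. At $s=0$ the Hamiltonian density dominates the normal component of the stress tensor of $U$. For $s$ of order one it is small on average, because a long segment in a typical direction meets points where $U$ is comparable to $M$.

\subsection{Notation and preliminaries}
Since $\nabla H=Af\ge0$, the function $H$ is nonnegative and nondecreasing in each variable. Let $T_\lambda V=(\lambda^{b_1}v_1,\dots,\lambda^{b_m}v_m)$. If $P\ge0$, then $\lambda^{-n}H(T_\lambda V)$ is nonincreasing in $\lambda>0$. With $\kappa=n/\min_ib_i$, we then have
\begin{equation}\label{doubling}
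V\cdot\nabla H(V)\le\kappa H(V),\qquad H(tV)\le t^\kappa H(V)\quad(t\ge1).
\end{equation}

We shall often use the weak Harnack inequality: if $w\ge0$ is continuous and superharmonic in $B_{2r}(x)$, then
\begin{equation}\label{WH}
\int_{B_r(x)}w+r^2\int_{B_r(x)}(-\Delta w)\le C(n)\,r^n\min_{\overline B_r(x)}w.
\end{equation}
For this and the other facts from potential theory used below, see \cite{AG}. By \eqref{coop}, all components of a supersolution are superharmonic.

The first lemma is a form of the classical principle that an infimum of supersolutions is a supersolution. It is the only place where cooperativity is used.

\begin{lemma}\label{touch}
Assume \eqref{coop}. Let $Z$ be a continuous $K$-valued function on an open subset of $\Rn$. Suppose that, for every point $\xi$ and every index $i$, there is a supersolution $W$ near $\xi$ such that $W\ge Z$ near $\xi$ and $w_i(\xi)=z_i(\xi)$. Then $-\Delta Z\ge f(Z)$ in the sense of distributions.
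\end{lemma}

\begin{proof}
Let $\Delta_\rho w(\xi)$ denote $2(n+2)\rho^{-2}$ times the mean of $w-w(\xi)$ over $B_\rho(\xi)$. By \eqref{coop}, $f_i(W(\xi))\ge f_i(Z(\xi))$. Hence
$$\limsup_{\rho\to0}\Delta_\rho z_i(\xi)\le\limsup_{\rho\to0}\Delta_\rho w_i(\xi)\le-f_i(Z(\xi)).$$
On a small ball, let $\psi$ be the Newtonian potential of the continuous function $f_i(Z)$. Then $\Delta_\rho\psi\to-f_i(Z)$, so that $\limsup_{\rho\to0}\Delta_\rho(z_i-\psi)\le0$ at every point. Consequently $z_i-\psi-\eps|\xi|^2-h$ has no interior local minimum if $\eps>0$ and $h$ is harmonic. Thus $z_i-\psi$ is superharmonic.
\end{proof}

Let $w\ge0$ be continuous and superharmonic in $B_4$, and let $G$ be the Green function of $B_3$. Denote by $\hat w$ the continuous function which equals $w$ on $\overline B_1$, is harmonic in $B_3\setminus\overline B_1$ and vanishes on $\partial B_3$. By the maximum principle $\hat w\le w$, so $\hat w$ is superharmonic. Hence $\hat w=G\mu_w$ for a finite measure $\mu_w\ge0$ supported in $\overline B_1$. For two such functions $w,z$ we put
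$$E(w,z)=\int w\,d\mu_z=\iint G(y,y')\,d\mu_w(y)\,d\mu_z(y').$$
The second expression shows that $E$ is symmetric. The first then shows that it is nondecreasing in each argument.

\begin{lemma}\label{pot}
Let $\underline w,\underline z$ be the minima of $w,z$ on $\overline B_1$. For every $\eps>0$,
\begin{align}
\int_{B_1}|\nabla w|\,|\nabla z|&\le CE(w,z),\label{pot1}\\
\int_{B_1}w\,|\nabla z|&\le\eps E(w,z)+C_\eps\underline w\,\underline z,\label{pot2}\\
E(w,z)&\le\int_{B_2}z\,(-\Delta w)+C\underline w\,\underline z.\label{pot3}
\end{align}
The constants depend only on $n$ and, where indicated, on $\eps$.
\end{lemma}

\begin{proof}
For $x,y\in\overline B_1$, $G(x,y)$ is comparable to $|x-y|^{2-n}$, and $|\nabla_xG(x,y)|\le C|x-y|^{1-n}$. In particular $\mu_w(\overline B_1)\le C\underline w$, and similarly for $z$. Estimate \eqref{pot1} follows from
$$\int_{\Rn}|x-y|^{1-n}|x-y'|^{1-n}\,dx=C|y-y'|^{2-n}.$$
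For \eqref{pot2} we use $|x-y|^{2-n}\le C|x-y|^{3/2-n}$ on $\overline B_1\times\overline B_1$. Since $n>5/2$, this gives
$$\int_{B_1}|x-y|^{2-n}|x-y'|^{1-n}\,dx\le C|y-y'|^{5/2-n}\le\eps|y-y'|^{2-n}+C_\eps .$$
Finally, let $\nu$ be the restriction of $-\Delta w$ to $B_2$. By the Riesz decomposition, $w-G\nu$ is nonnegative, and it is harmonic in $B_2$. By Harnack's inequality it is at most $C\underline w$ on $\overline B_1$. Therefore
$$E(w,z)\le\int G\nu\,d\mu_z+C\underline w\,\underline z=\int\hat z\,d\nu+C\underline w\,\underline z.$$
Since $\hat z\le z$, we obtain \eqref{pot3}.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\

\smallskip
{\bf Step 1.} {\it Minima over segments.}
Fix $\omega\in S^{n-1}$ and write $x=x'+t\omega$ with $x'\perp\omega$. The operators $\nabla'$, ${\rm div}'$ and $\Delta'$ act on $x'$. For $x\in B_4$ and $0\le s\le1$, define $Z=(z_1,\dots,z_m)$ by
$$z_i(x,s)=\min_{|\tau|\le s}u_i(x+\tau\omega).$$
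Since $U\in C^1$, the function $Z$ is locally Lipschitz. It is nonincreasing in $s$, and
\begin{equation}\label{Zle}
0\le Z(x,s)\le U(x),\qquad Z(x,s)\le U(x+s\omega).
\end{equation}

Fix $i$ and $(x_0,s_0)\in B_4\times(0,1)$, and let the minimum defining $z_i(x_0,s_0)$ be attained at $y=x_0+\tau_0\omega$. Choose $\iota\in\{-1,1\}$ with $\tau_0=\iota|\tau_0|$, and set
$$W(x,s)=U\bigl(x+\iota(|\tau_0|+s-s_0)\omega\bigr).$$
For $s\ge s_0/2$ we have $-s\le|\tau_0|+s-s_0\le s$. Hence $W\ge Z$ near $(x_0,s_0)$, and $w_i(x_0,s_0)=z_i(x_0,s_0)$. This has three consequences.

First, $W(\cdot,s_0)$ is a translate of $U$. By Lemma \ref{touch}, each $z_i(\cdot,s)$ is superharmonic in $B_4$.

Second, for fixed $t$, the map $(x',s)\mapsto W(x'+t\omega,s)$ is the composition of $U$ with an isometry of $\Rn$. It is therefore a supersolution. Applying Lemma \ref{touch} for each $t$ and integrating in $t$, we get
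\begin{equation}\label{Zsuper}
\partial_s^2Z+\Delta'Z+f(Z)\le0\quad\text{in }\mathcal D'\bigl(B_4\times(0,1)\bigr).
\end{equation}

Third, if $z_i$ is differentiable at $(x_0,s_0)$, then it has the same differential as $w_i$ there. Since $\partial_sz_i\le0$, we obtain, almost everywhere,
\begin{equation}\label{Zgrad}
\nabla_xz_i(x_0,s_0)=\nabla u_i(y),\qquad\partial_sz_i(x_0,s_0)=-|\partial_\omega u_i(y)|,
\end{equation}
with $|y-x_0|\le s_0$. In particular $|\partial_sz_i|\le|\nabla_xz_i|$.

\smallskip
{\bf Step 2.} {\it The Hamiltonian inequality.}
Set
$$\mathcal H=\tfrac12\la\partial_sZ,\partial_sZ\ra-\tfrac12\la\nabla'Z,\nabla'Z\ra+H(Z),\qquad J=\sum_{i,j}a_{ij}\,\partial_sz_i\,\nabla'z_j .$$
We claim that
\begin{equation}\label{flux}
\partial_s\mathcal H+{\rm div}'J\ge0\quad\text{in }\mathcal D'\bigl(B_4\times(0,1)\bigr).
\end{equation}
Let $Z^k$ and $f^k$ be mollifications of $Z$ and $f(Z)$ in $(x,s)$. The vectors $\partial_sZ^k$ and $\partial_s^2Z^k+\Delta'Z^k+f^k$ are both nonpositive. Since $A$ is symmetric with nonnegative entries,
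\begin{align*}
0&\le\la\partial_sZ^k,\partial_s^2Z^k+\Delta'Z^k+f^k\ra\\
&=\tfrac12\partial_s\bigl(\la\partial_sZ^k,\partial_sZ^k\ra-\la\nabla'Z^k,\nabla'Z^k\ra\bigr)
+{\rm div}'\sum_{i,j}a_{ij}\partial_sz^k_i\,\nabla'z^k_j+\la\partial_sZ^k,f^k\ra .
\end{align*}
The first derivatives of $Z^k$ converge in $L^2_{loc}$, and $f^k\to f(Z)$ locally uniformly. Moreover $\la\partial_sZ,f(Z)\ra=\partial_sH(Z)$ by \eqref{var}. This proves \eqref{flux}.

By \eqref{Zgrad}, $\mathcal H$ and $J$ are bounded on $B_1\times(0,1)$, and
$$|\mathcal H|+|J|\le C\bigl(\Gamma(Z)+H(Z)\bigr),$$
where $\Gamma(Z)$ is formed with the gradients in $x$. Also, as $s\to0$, $\mathcal H(x,s)$ converges essentially uniformly on $B_1$ to
$$\tfrac12\sum_{i,j}a_{ij}|\partial_\omega u_i|\,|\partial_\omega u_j|-\tfrac12\la\nabla'U,\nabla'U\ra+H(U).$$
This is at least $\la\partial_\omega U,\partial_\omega U\ra-\frac12\la\nabla U,\nabla U\ra+H(U)$. We test \eqref{flux} with $\eta(x)\min(ks,1-s)$ and let $k\to\infty$. This yields
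\begin{equation}\label{slice}
\int\eta\Bigl(\la\partial_\omega U,\partial_\omega U\ra-\tfrac12\la\nabla U,\nabla U\ra+H(U)\Bigr)\le C\int_0^1\!\!\int_{B_1}\bigl(\Gamma(Z)+H(Z)\bigr)\,dx\,ds.
\end{equation}

\smallskip
{\bf Step 3.} {\it Removing the derivatives of $Z$.}
Let $\mu_j=\mu_{u_j}$. By \eqref{pot1}, \eqref{Zle} and the monotonicity of $E$,
\begin{equation}\label{GZ}
\begin{aligned}
\int_{B_1}\Gamma(Z(\cdot,s))&\le C\sum_{i,j}a_{ij}E\bigl(z_i(\cdot,s),z_j(\cdot,s)\bigr)\\
&\le C\sum_{i,j}a_{ij}E\bigl(z_i(\cdot,s),u_j\bigr)=C\sum_{i,j}a_{ij}\int z_i(x,s)\,d\mu_j(x).
\end{aligned}
\end{equation}
The measures $\mu_j$ do not depend on $(\omega,s)$, and their masses are at most $CM_j$.

\smallskip
{\bf Step 4.} {\it Averaging over directions.}
Let $d\omega$ be the uniform probability measure on $S^{n-1}$, and let $0<\eps<1$ and $x\in\overline B_1$. By \eqref{Zle}, polar coordinates centered at $x$, and \eqref{WH},
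\begin{equation}\label{far}
\int_{S^{n-1}}\int_\eps^1z_i(x,s)\,ds\,d\omega\le C\eps^{1-n}\int_{B_2}u_i\le C\eps^{1-n}M_i .
\end{equation}
Using $z_i\le u_i(x)$ for $s\le\eps$, we deduce that
\begin{equation}\label{avz}
\int_{S^{n-1}}\int_0^1z_i(x,s)\,ds\,d\omega\le\eps u_i(x)+C_\eps M_i .
\end{equation}
By \eqref{far} and Chebyshev's inequality, there is $\Lambda=\Lambda(n,m,\eps)\ge1$ such that $Z(x,s)\le\Lambda M$ outside a set of pairs $(\omega,s)$ of measure at most $2\eps$. (If $M_i=0$, then $z_i=0$.) On the exceptional set we have $H(Z)\le H(U(x))$. Hence, by \eqref{doubling},
\begin{equation}\label{avH}
\int_{S^{n-1}}\int_0^1H(Z(x,s))\,ds\,d\omega\le2\eps H(U(x))+\Lambda^\kappa H(M).
\end{equation}
The mean of $\la\partial_\omega U,\partial_\omega U\ra$ over $\omega$ is $\frac1n\la\nabla U,\nabla U\ra$. We insert \eqref{GZ} in \eqref{slice}, integrate in $\omega$, and use \eqref{avz} and \eqref{avH}. With $\mathcal E=\sum_{i,j}a_{ij}E(u_i,u_j)$, we obtain
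\begin{equation}\label{trace}
\begin{aligned}
\int\eta\Bigl(nH(U)-\frac{n-2}2\la\nabla U,\nabla U\ra\Bigr)
&\le C\eps\Bigl(\mathcal E+\int_{B_1}H(U)\Bigr)\\
&\qquad+C_\eps\bigl(\la M,M\ra+H(M)\bigr).
\end{aligned}
\end{equation}

\smallskip
{\bf Step 5.} {\it Conclusion.}
We integrate by parts and use \eqref{weights} and the symmetry of $A$:
$$-\int\eta\la bU,\Delta U\ra=\frac{n-2}2\int\eta\la\nabla U,\nabla U\ra+\sum_{i,j}a_{ij}b_i\int u_i\nabla\eta\cdot\nabla u_j .$$
By \eqref{pot2}, the last sum is at most $C\eps\mathcal E+C_\eps\la M,M\ra$ in absolute value. By \eqref{pot3},
$$\mathcal E\le-\int_{B_2}\la U,\Delta U\ra+C\la M,M\ra.$$
Together with \eqref{trace}, this gives \eqref{keyineq} with $C\eps$ in place of $\eps$. No constant depends on $A$ or $f$. \qed

\subsection{A priori estimates and proof of Theorem \ref{main}}
Put
$$N(x,r)=r^{n-2}\la M(x,r),M(x,r)\ra+r^nH(M(x,r)).$$
Since the constants in Theorem \ref{key} do not depend on $f$, we may apply it to $U(x+r\,\cdot)$, with $r^2f$ and $r^2H$ in place of $f$ and $H$.

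\begin{proposition}\label{local}
Assume \eqref{coop}--\eqref{poh}. If $U$ satisfies \eqref{ineq} in $B_{10R}(x_0)$, then
$$\int_{B_{R/2}(x_0)}H(U)\le C(n,m,b,\delta)\,N(x_0,R).$$
\end{proposition}

\begin{proof}
By \eqref{ineq}, $nH(U)+\la bU,\Delta U\ra\ge\delta H(U)$ and $-\la U,\Delta U\ra\le\kappa H(U)$. If $B_{5r}(x)\subset B_{5R}(x_0)$, Theorem \ref{key} thus gives, for every $\eps>0$,
$$\int_{B_{r/2}(x)}H(U)\le\eps\int_{B_{2r}(x)}H(U)+C_\eps N(x,r).$$
A minimum does not exceed a mean, so \eqref{WH} on $B_{5R}(x_0)$ implies $M(x,r)\le C(R/r)^nM(x_0,R)$. By \eqref{doubling}, it follows that $N(x,r)\le C(R/r)^kN(x_0,R)$ with $k=n\max(2,\kappa)$. The conclusion follows from Lemma \ref{absorb}.
\end{proof}

It remains to show that $N(0,R)\to0$. The first step concerns the minima on spheres, a familiar tool for elliptic inequalities (see \cite{AS}).

\begin{lemma}\label{entire}
Assume \eqref{coop}, \eqref{var}, and $f\neq0$ on $K\setminus\{0\}$. Let $U$ be a supersolution in $\Rn$, let $x_0\in\Rn$, and put $M(r)=M(x_0,r)$. Then $M(r)\to0$ as $r\to\infty$, and
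\begin{equation}\label{HM}
H(M(r))\le C(n)\,r^{-2}\la M(r),M(r)\ra,\qquad r>0.
\end{equation}
\end{lemma}

\begin{proof}
Take $x_0=0$. By the minimum principle, $M(|x|)$ is the componentwise minimum of $U(Ox)$ over all rotations $O$. By Lemma \ref{touch}, the locally Lipschitz, nonincreasing function $M$ satisfies
\begin{equation}\label{ode}
M''+\frac{n-1}rM'+f(M)\le0\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
By \eqref{WH}, $\int_{B_r}f(M(|x|))\,dx\le Cr^{n-2}U(0)$. Hence the limit of $M$ at infinity is a zero of $f$, so it equals $0$. Since $r^{n-1}|M_i'|$ is nondecreasing, integration from $r$ to $\infty$ gives $r|M_i'(r)|\le(n-2)M_i(r)$ for a.e.\ $r$.

As in Step 2, we mollify \eqref{ode}, multiply by the mollification of $AM'\le0$, and pass to the limit. This gives
$$\Bigl(\tfrac12\la M',M'\ra+H(M)\Bigr)'\ge-\frac{n-1}r\la M',M'\ra\ge-Cr^{-3}\la M,M\ra .$$
The expression in parentheses tends to $0$ at infinity, and $\la M,M\ra$ is nonincreasing. Integrating from $r$ to $\infty$, we obtain \eqref{HM}.
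\end{proof}

\begin{lemma}\label{decay}
Assume \eqref{weights}, $H>0$ on $K\setminus\{0\}$, and $P\ge\delta H$ near $0$ for some $\delta>0$. Suppose that $V_r\in K$ satisfy $V_r\to0$ and $H(V_r)\le Cr^{-2}\la V_r,V_r\ra$ as $r\to\infty$. Then $r^{n-2}\la V_r,V_r\ra\to0$.
\end{lemma}

\begin{proof}
Let $\rho(V)=\max_iv_i^{1/b_i}$, and choose $\rho_0>0$ such that $P\ge\delta H$ on $\{\rho\le\rho_0\}$. As long as $T_\lambda V$ stays in this set, $\lambda^{\delta-n}H(T_\lambda V)$ is nonincreasing in $\lambda$. Since $H$ has a positive minimum on $\{\rho=\rho_0\}$, we get $H(V)\ge c\rho(V)^{n-\delta}$ on $\{\rho\le\rho_0\}$. By \eqref{weights}, $\la V,V\ra\le C\rho(V)^{n-2}$. The hypothesis therefore implies $(r\rho(V_r))^2\le C\rho(V_r)^\delta\to0$. Hence $r^{n-2}\la V_r,V_r\ra\le C(r\rho(V_r))^{n-2}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{var} and \eqref{poh}, solutions of \eqref{sys} satisfy \eqref{ineq}. Let $U$ satisfy \eqref{ineq} in $\Rn$. Lemmas \ref{entire} and \ref{decay} show that $N(0,R)\to0$ as $R\to\infty$. By Proposition \ref{local}, $H(U)\equiv0$. Hence $U\equiv0$ by \eqref{nondeg}.
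\end{proof}

\section{Proof of Theorems \ref{energy} and \ref{harnack}}\label{SPU}

Under \eqref{theta}, estimate \eqref{HM} has a local version.

\begin{lemma}\label{locHM}
Assume \eqref{coop}, \eqref{var} and \eqref{theta}. If $U$ is a supersolution in $B_{2r}(x)$ and $M=M(x,r)$, then $H(M)\le C(n,m,\theta)\,r^{-2}\la M,M\ra$.
\end{lemma}

\begin{proof}
By \eqref{WH}, there is $\Lambda=\Lambda(n,m)$ such that $U\le\Lambda M$ on at least half of $B_r(x)$. On this set,
$$\theta H(M)\le\theta H(U)\le\la U,f(U)\ra\le\Lambda\la M,-\Delta U\ra.$$
We integrate and use \eqref{WH} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Let $M=M(x,R)$, so that $M(x,4R)\le M$. By Proposition \ref{local} and Lemma \ref{locHM},
$$\int_{B_{2R}(x)}H(U)\le CN(x,4R)\le CR^{n-2}\la M,M\ra .$$
After scaling, \eqref{pot1} and \eqref{pot3} give
$$\int_{B_R(x)}\Gamma(U)\le-C\int_{B_{2R}(x)}\la U,\Delta U\ra+CR^{n-2}\la M,M\ra .$$
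Since $-\la U,\Delta U\ra\le\kappa H(U)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
{\bf Step 1.} {\it Normalization.}
Let $R=d/40$ and $M=M(x,R)$. Theorem \ref{energy} applies, with \eqref{sigma} and $\theta=1/L$. If $M_1M_2=0$, it shows that $H(u,v)=0$ on $B_R(x)$. Then $u=v=0$ there, hence in $\Omega$ by the strong maximum principle, and there is nothing to prove.

Otherwise we replace $u$, $v$ and $H(s,t)$ by
$$\frac{u(x+R\,\cdot)}{M_1},\qquad\frac{v(x+R\,\cdot)}{M_2},\qquad\frac{R^2H(M_1s,M_2t)}{M_1M_2}.$$
This preserves \eqref{ham} and all the hypotheses, with the same $p,q,L$. Now both $u$ and $v$ have minimum $1$ on $\overline B_1$. Put $h=1+H(u,v)$. By Theorem \ref{energy} and \eqref{WH},
\begin{equation}\label{L1}
\int_{B_1}(h+u+v)\le C.
\end{equation}
In particular $H(1,1)\le C$. By \eqref{hamP}, $H(\lambda^{1/(q+1)}s,\lambda^{1/(p+1)}t)\le\lambda H(s,t)$ for $\lambda\ge1$. Therefore
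\begin{equation}\label{Hup}
H(s,t)\le C(1+s^{q+1}+t^{p+1}),\qquad H(0,2t)\le2^{p+1}H(0,t).
\end{equation}

{\bf Step 2.} {\it Bounds on the sources.}
At a given point, let $t=\max(v,h^{1/(p+1)})$. Then $H(0,t)\le Ch$: this follows from monotonicity if $t=v$, and from \eqref{Hup} otherwise. By convexity in $v$ and \eqref{dom},
$$0\le H_v(u,v)\le\frac{H(u,v+t)}t\le L\,\frac{H(u,0)+H(0,2t)}t\le Ch^{p/(p+1)}.$$
In the same way, $0\le H_u(u,v)\le Ch^{q/(q+1)}$.

{\bf Step 3.} {\it Bootstrap.}
Let $\beta=\frac1{p+1}+\frac1{q+1}-\frac{n-2}n>0$ and $\beta_0=\min(\beta,2/n)$. Suppose that $\|h\|_{L^r(B_\rho)}\le C$ for some $r\in[1,\infty)$ and $\rho\le1$. We decompose $u$ into a Newtonian potential and a harmonic function. By Step 2, Young's inequality and \eqref{L1}, $u$ is bounded in $L^s(B_{\rho/2})$ for every $s\in(0,\infty]$ with $\frac1s>\frac p{(p+1)r}-\frac2n$. Moreover,
$$(q+1)\Bigl(\frac p{(p+1)r}-\frac2n\Bigr)=\frac1r+(q+1)\Bigl(\frac{2/n-\beta}r-\frac2n\Bigr)\le\frac1r-\beta_0 .$$
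The same argument applies to $v$. By \eqref{Hup}, $h$ is thus bounded in $L^{\tilde r}(B_{\rho/2})$ for every $\tilde r\in[1,\infty]$ with $1/\tilde r>1/r-\beta_0$.

Starting from \eqref{L1}, we reach $\tilde r=\infty$ in finitely many steps. Thus $h$ is bounded near the origin, and so are $u$ and $v$, by Step 2 and \eqref{L1}. In the original variables, this means that, for some $c=c(n,p,q)\in(0,1)$,
$$u\le CM_1,\qquad v\le CM_2,\qquad H(u,v)\le CM_1M_2R^{-2}\quad\text{in }B_{cR}(x).$$
This proves \eqref{point}, and the Harnack inequalities on $B_{cR}(x)$. A chain of such balls gives \eqref{harn}.
\end{proof}

\section{Proof of Theorems \ref{bounded}, \ref{half} and \ref{sharp}}\label{SPR}

\subsection{Proof of Theorem \ref{bounded}}
Choose $\rho_0>0$ such that $P(V)\ge\delta H(V)$ for $|V|\le\rho_0$. Since $U$ is bounded, it is Lipschitz on $\Rn$. By \eqref{HM} and \eqref{nondeg}, $M(x,r)\to0$ as $r\to\infty$, uniformly in $x$. By \eqref{WH}, there is thus $\ell>0$ such that every ball of radius $\ell$ contains a point where $|U|<\rho_0/2$.

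If $|U(x)|>\rho_0$, then $B_\ell(x)$ contains a point where $|U|=\rho_0/2$. On a ball of fixed radius around that point we have $\rho_0/4\le|U|\le\rho_0$, hence $P(U)\ge c>0$. Consequently, for every $x\in\Rn$,
$$H(U(x))\le\delta^{-1}P(U(x))+C\int_{B_{\ell+1}(x)}P(U).$$
Let $S(R)=\int_{B_R}H(U)$ and $R\ge\ell+1$. By the preceding inequality, \eqref{doubling}, and Theorem \ref{key} at scale $4R$,
$$S(R)\le C\int_{B_{2R}}P(U)\le C\eps S(8R)+C_\eps N(0,4R).$$
Choose $\eps$ such that $C\eps\le8^{-n-1}$, and iterate. Since $S(R)=O(R^n)$, we get $S(R)\le C\sup_{r\ge4R}N(0,r)$. This tends to $0$ as $R\to\infty$ by Lemmas \ref{entire} and \ref{decay}. Hence $U\equiv0$. \qed

\subsection{Proof of Theorem \ref{half}}
Since $f(U)$ is continuous on $\overline{\Rn_+}$, boundary regularity gives $U\in W^{2,r}_{loc}(\overline{\Rn_+})$ for all finite $r$. In particular $U\in C^1(\overline{\Rn_+})$. Write $x=(x',x_n)$, denote balls in $\R^{n-1}$ by $B'$, and set
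$$g(x')=\la\partial_nU,\partial_nU\ra(x',0)\ge0,\qquad e=\Gamma(U)+H(U).$$
Let $M_x=M(x,x_n/40)$, and let $\bar e(x)$ be the mean of $e$ over $B_{x_n/40}(x)$.

\smallskip
{\bf Step 1.} {\it Interior bounds.}
Comparison with a radial harmonic function in the annulus $B_{x_n}(x)\setminus B_{x_n/40}(x)$ gives $M_x\le Cx_n\partial_nU(x',0)$. By Theorem \ref{energy},
\begin{equation}\label{ebar}
\bar e(x)\le Cx_n^{-2}\la M_x,M_x\ra\le Cg(x').
\end{equation}
By \eqref{WH}, $M_y\le CM_x$ whenever $|y-x|\le x_n/4$. Let $V_R=M_{(0,R)}$. Chaining this inequality, we find $k=k(n)$ such that
\begin{equation}\label{chain}
M_x\le C(R/x_n)^kV_R,\qquad|x'|\le5R,\quad0<x_n\le2R.
\end{equation}

{\bf Step 2.} {\it A bound on the boundary.}
The vector field
$$\sum_{i,j}a_{ij}\,\partial_nu_i\,\nabla u_j-\Bigl(\tfrac12\la\nabla U,\nabla U\ra-H(U)\Bigr)(0,\dots,0,1)$$
is divergence free. Its norm is at most $Ce$, and its last component equals $g/2$ on the boundary. Testing with a cutoff function, we get, for $y'\in\R^{n-1}$ and $r>0$,
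$$\int_{B'_{r/2}(y')}g\le\frac Cr\int_{B_r((y',0))\cap\Rn_+}e\le\frac Cr\int_{B'_{2r}(y')\times(0,2r)}\bar e .$$
The second inequality follows from Fubini's theorem, because $z\in B_{x_n/40}(x)$ whenever $x\in B_{z_n/50}(z)$.

Suppose that $B'_{5r}(y')\subset B'_{5R}(0)$. Where $x_n<\eps r$, we use $\bar e\le Cg$. Where $x_n\ge\eps r$, we use the first inequality in \eqref{ebar} together with \eqref{chain}. This gives
$$\int_{B'_{r/2}(y')}g\le C\eps\int_{B'_{2r}(y')}g+C_\eps(R/r)^{2k}R^{n-3}\la V_R,V_R\ra .$$
By Lemma \ref{absorb},
\begin{equation}\label{gR}
\int_{B'_{R/2}(0)}g\le CR^{n-3}\la V_R,V_R\ra .
\end{equation}

{\bf Step 3.} {\it Conclusion.}
By Lemma \ref{locHM} and \eqref{ebar},
$$H(V_R)\le CR^{-2}\la V_R,V_R\ra\le Cg(0).$$
Conditions \eqref{nondeg} and \eqref{theta} imply $H(V)\ge c|V|^\theta$ for $|V|\ge1$, so $V_R$ is bounded. The first inequality then shows that $H(V_R)\to0$, hence $V_R\to0$, as $R\to\infty$. By Lemma \ref{decay} and \eqref{gR}, $g\equiv0$. Now \eqref{ebar} gives $H(U)\equiv0$, and so $U\equiv0$. \qed

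\subsection{Proof of Theorem \ref{sharp}}
By \eqref{var} and \eqref{homog}, $H(\lambda^{\alpha_1}u_1,\dots,\lambda^{\alpha_m}u_m)=\lambda^{\gamma+2}H(U)$. Hence $\sum_i\alpha_iu_i\partial_iH=(\gamma+2)H$, which implies \eqref{nondeg} and \eqref{theta}. The weights $b_i=(n-2)\alpha_i/\gamma$ satisfy \eqref{weights}, and
$$P=\frac{2(\gamma-n+2)}\gamma\,H .$$
If $\gamma>n-2$, Theorem \ref{main} applies.

Assume that $\gamma\le n-2$, so that $P\le0$. Let $\mathbf 1=(1,\dots,1)$, and consider the radial solutions of
\begin{equation}\label{ball}
-\Delta V=\lambda f(V)\ \text{ in }B_1,\qquad V=\mathbf 1\ \text{ on }\partial B_1,\qquad\lambda\ge0.
\end{equation}
They are radially nonincreasing. Lemma \ref{locHM} gives $\lambda H(M)\le C\la M,M\ra$, where $M=V(1/2)\ge\mathbf 1$. With $\rho=\max_iM_i^{1/\alpha_i}\ge1$, this implies $\lambda\rho^{\gamma+2}\le C\rho^\gamma$. Hence $\lambda\le\lambda_0$ for some constant $\lambda_0$.

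Problem \eqref{ball} is equivalent to $W=\lambda(-\Delta)^{-1}f(W_++\mathbf 1)$ for $W=V-\mathbf 1$, with zero Dirichlet conditions. The map on the right is compact on the space of continuous radial functions. There is no solution for $\lambda=2\lambda_0$. By Schaefer's fixed point theorem \cite[Theorem 11.3]{GT}, there are therefore solutions $(\lambda_k,V_k)$ with $\rho_k=\max_iv_{k,i}(0)^{1/\alpha_i}\to\infty$. Put
$$R_k=\rho_k\sqrt{\lambda_k},\qquad u_{k,i}(r)=\rho_k^{-\alpha_i}v_{k,i}(r/R_k).$$
Then $U_k$ solves \eqref{sys} in $B_{R_k}$, $U_k\le\mathbf 1$, $\max_iu_{k,i}(0)=1$ and $U_k(R_k)\to0$. We also have $|U_k'(r)|\le Cr$ and $|U_k''|\le C$. Along a subsequence, $R_k\to R\in(0,\infty]$, and $U_k$ converges to a bounded radial solution $U$ in $B_R$ with $U(0)\neq0$.

It remains to exclude $R<\infty$. In that case $U(R)=0$, and the identity
$$\Bigl(r^n\bigl(\tfrac12\la U',U'\ra+H(U)\bigr)+r^{n-1}\la bU,U'\ra\Bigr)'=r^{n-1}P(U)\le0$$
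gives $\la U'(R),U'(R)\ra\le0$. Each $-r^{n-1}u_i'$ is nonnegative and nondecreasing, so $\la U',U'\ra\equiv0$ on $(0,R)$. Since
$$\Bigl(\tfrac12\la U',U'\ra+H(U)\Bigr)'=-\frac{n-1}r\la U',U'\ra,$$
it follows that $H(U(0))=H(U(R))=0$. This contradicts $U(0)\ne0$. \qed

\section{Appendix: An absorption lemma}

The following covering argument is due to L.~Simon \cite{Si}.

\begin{lemma}\label{absorb}
For every integer $d\ge1$ and every $k\ge0$ there exists $\eps=\eps(d,k)>0$ with the following property. Let $g\ge0$ be integrable on a ball $B_{5R}(x_0)\subset\R^d$, and let $Q\ge0$. If
$$\int_{B_{r/2}(x)}g\le\eps\int_{B_{2r}(x)}g+(R/r)^kQ\quad\text{whenever }B_{5r}(x)\subset B_{5R}(x_0),$$
then $\int_{B_{R/2}(x_0)}g\le2Q$.
\end{lemma}

\begin{proof}
Let $\Theta<\infty$ be the supremum of $(r/R)^k\int_{B_{r/2}(x)}g$ over all admissible pairs $(x,r)$. The ball $B_{2r}(x)$ can be covered by $C(d)$ balls $B_{r/4}(y)$ with $y\in B_{2r}(x)$, and each pair $(y,r/2)$ is again admissible. Hence $\Theta\le\eps\,C(d)\,2^k\Theta+Q$. It suffices to take $\eps=2^{-k-1}/C(d)$.
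\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D.H. Armitage, S.J. Gardiner, {\it Classical Potential Theory}, Springer, 2001.

\bibitem{AS} S.N. Armstrong, B. Sirakov, Nonexistence of positive supersolutions of elliptic equations via the maximum principle, {\it Comm. Partial Differential Equations} 36 (2011), 2011--2047.

\bibitem{BY} F. Bian, H. Yang, On the sharpness of a Liouville exponent in a competitive elliptic Schr\"odinger system, arXiv:2611.11198.

\bibitem{dFF} D.G. de Figueiredo, P.L. Felmer, A Liouville-type theorem for elliptic systems, {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 21 (1994), 387--397.

\bibitem{GS} B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, {\it Comm. Pure Appl. Math.} 34 (1981), 525--598.

\bibitem{GT} D. Gilbarg, N.S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

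\bibitem{Gui} C. Gui, Hamiltonian identities for elliptic partial differential equations, {\it J. Funct. Anal.} 254 (2008), 904--933.

\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng, T. Yuan, Classification of positive solutions to the critical Lane-Emden system, arXiv:2610.27875.

\bibitem{HLZ} H. Hu, Z. Long, W. Zou, Weighted potential and Green systems with Dini coefficients and primitive growth, arXiv:2610.26656.

\bibitem{MW} L. Mei, J. Wei, A proof of the fractional Lane-Emden conjecture, arXiv:2610.10188.

\bibitem{Mi93} E. Mitidieri, A Rellich type identity and applications, {\it Comm. Partial Differential Equations} 18 (1993), 125--151.

\bibitem{Mi26} E. Mitidieri, The Lane-Emden conjecture via the Rellich identity and De Giorgi-Stampacchia truncations, arXiv:2612.18920.

\bibitem{OA} OpenAI, The subcritical H\'enon-Lane-Emden conjecture, preprint, September 2026, github.com/openai/math.

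\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I: Elliptic equations and systems, {\it Duke Math. J.} 139 (2007), 555--579.

\bibitem{PS} P. Pucci, J. Serrin, A general variational identity, {\it Indiana Univ. Math. J.} 35 (1986), 681--703.

\bibitem{QS12} P. Quittner, Ph. Souplet, Optimal Liouville-type theorems for noncooperative elliptic Schr\"odinger systems and applications, {\it Comm. Math. Phys.} 311 (2012), 1--19.

\bibitem{QS} P. Quittner, Ph. Souplet, Liouville theorems and universal estimates for superlinear elliptic problems without scale invariance, arXiv:2407.04154.

\bibitem{RZ} W. Reichel, H. Zou, Non-existence results for semilinear cooperative elliptic systems via moving spheres, {\it J. Differential Equations} 161 (2000), 219--243.

\bibitem{SZ96} J. Serrin, H. Zou, Non-existence of positive solutions of Lane-Emden systems, {\it Differential Integral Equations} 9 (1996), 635--653.

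\bibitem{SZ98} J. Serrin, H. Zou, Existence of positive entire solutions of elliptic Hamiltonian systems, {\it Comm. Partial Differential Equations} 23 (1998), 577--599.

\bibitem{SZ02} J. Serrin, H. Zou, Cauchy-Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities, {\it Acta Math.} 189 (2002), 79--142.

\bibitem{Si} L. Simon, Schauder estimates by scaling, {\it Calc. Var. Partial Differential Equations} 5 (1997), 391--407.

\bibitem{So} Ph. Souplet, The proof of the Lane-Emden conjecture in four space dimensions, {\it Adv. Math.} 221 (2009), 1409--1427.

\bibitem{vdV} R.C.A.M. van der Vorst, Variational identities and applications to differential systems, {\it Arch. Rational Mech. Anal.} 116 (1992), 375--398.

\end{thebibliography}

\end{document}
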